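\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in, footskip=1cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\newcommand{\mmod}[1]{\,\,({\rm mod}\,\,#1)}
\newcommand{\balp}{{\boldsymbol \alpha}}
\newcommand{\bbet}{{\boldsymbol \beta}}
\newcommand{\btet}{{\boldsymbol \theta}}

\begin{document}
\title[A short proof for a Vinogradov subsystem]{A short proof of the main conjecture\\ for a Vinogradov subsystem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We give an elementary proof of Wooley's theorem that the bound
\[
\int_{[0,1)^{k-1}}\biggl| \sum_{1\le x\le X}e(\beta_2x^2+\ldots +\beta_kx^k)\biggr|^{2s}\d\bbet
\ll X^{s+\varepsilon}+X^{2s-(k^2+k-2)/2}
\]
holds for all $k\ge 2$, $s>0$ and $\varepsilon>0$. The original proof depends on the main conjecture in Vinogradov's
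mean value theorem and on its analogue over $\mathbb Z[\tau]/(\tau^2)$. We prove both from first principles by one
short argument, which combines a weighted form of Linnik's lemma with a pointwise choice of scale. It uses neither
decoupling nor induction on the degree.
\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to give a short proof of the sharp mean value estimate for the Vinogradov system with its
linear equation removed. Fix an integer $k\ge 2$, write $e(z)={\rm e}^{2\pi {\rm i}z}$, and for $X\in \mathbb N$ and
$s>0$ put
\[
f_k(\bbet;X)=\sum_{1\le x\le X}e(\beta_2x^2+\ldots +\beta_kx^k)\quad \text{and}\quad
I_{s,k}(X)=\int_{[0,1)^{k-1}}|f_k(\bbet;X)|^{2s}\d\bbet .
\]
The estimate in question is due to Wooley \cite[Theorem 1.1]{Woo2026a}.

\begin{theorem}\label{theorem1.1}
For all $k\ge 2$, $s>0$ and $\varepsilon>0$, one has
\begin{equation}\label{1.1}
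I_{s,k}(X)\ll X^{s+\varepsilon}+X^{2s-(k^2+k-2)/2}.
\end{equation}
\end{theorem}

This bound is best possible apart from the factor $X^\varepsilon$. It had earlier been obtained for $s\le k(k-1)/2$ by
Wooley \cite[Corollary 1.2]{Woo2019}, and for $s\le (k^2-1)/2$ by Brandes and Wooley \cite[Theorem 1.1]{BW2017}.\par

The proof in \cite{Woo2026a} shifts the variables so as to reduce the problem to two translation-dilation invariant mean
values, and the difficulty lies in estimating these. Following \cite{Woo2026b}, we view both as Vinogradov systems over
a ring. Throughout, we write
\[
t=1+2+\ldots +k\quad \text{and}\quad u=t-1=(k^2+k-2)/2.
\]
When $d\in \{1,2\}$, let $R_d=\mathbb Z[\tau]/(\tau^d)$. Thus $R_1=\mathbb Z$, and we identify $z+h\tau\in R_2$ with
$(z,h)\in \mathbb Z^2$. Let $\mathcal B(X)$ be the set of elements of $R_d$ with all coordinates in $[0,X)$, and let
$J_d(X)$ be the number of solutions of
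\begin{equation}\label{1.2}
x_1^j+\ldots +x_t^j=y_1^j+\ldots +y_t^j\quad (1\le j\le k),
\end{equation}
with $x_i,y_i\in \mathcal B(X)$.

\begin{theorem}\label{theorem1.2}
When $d\in \{1,2\}$ and $\varepsilon>0$, one has $J_d(X)\ll X^{dt+\varepsilon}$.
\end{theorem}

Both cases are known. The case $d=1$ is the main conjecture in Vinogradov's mean value theorem, proved by Bourgain,
Demeter and Guth \cite{BDG2016} and by Wooley \cite{Woo2016, Woo2019}. There are shorter treatments by Heath-Brown
\cite{HB2022} for $k=3$, and by Guo, Li, Yung and Zorin-Kranich \cite{GLYZ2021} in general. The case $d=2$ follows from
the multidimensional decoupling theorem of Guo and Zorin-Kranich \cite{GZK2020}, or from Wooley's extension of nested
efficient congruencing to $R_2$ (see \cite[Corollary 1.4]{Woo2026b}). The proofs for general $k$ all establish a more
general weighted inequality by induction on the degree, with an iteration of mixed mean values at each stage.\par

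Our contribution is a direct proof of Theorem \ref{theorem1.2} that treats both cases together and uses none of these
results. Its ingredients are orthogonality, H\"older's inequality and a Vandermonde determinant. The only outside result
needed for Theorem \ref{theorem1.1} is Weyl's classical estimate, and this serves only to remove a factor
$X^\varepsilon$ when $s>u$.\par

The closest antecedent of our argument is a heuristic of Wooley \cite[\S11]{Woo2012}. In the $p$-adic method of Linnik
\cite{Lin1943}, as developed in efficient congruencing, one meets the congruences
\[
x_1^j+\ldots +x_k^j\equiv y_1^j+\ldots +y_k^j\mmod{p^{jn}}\quad (1\le j\le k).
\]
The heuristic is to proceed as though these forced $x_i\equiv y_i\mmod{p^{in}}$ for $1\le i\le k$. Multigrade efficient
congruencing \cite{Woo2015b} approximates this by extracting pairs of variables one at a time with H\"older's inequality.
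We also remove one pair at a time, but we do so by \emph{dividing} by a square function. Let $S_n$ be the sum of the
squared moduli of the exponential sums over the residue classes modulo $p^n$. Once the $i$-th pair is known to be
congruent modulo $p^{in}$, its contribution is at most $S_{in}$, and so a denominator $S_nS_{2n}\cdots S_{kn}$ cancels
the $k$ pairs in turn. A pigeonhole argument then shows that, at almost every point, there is a value of $n$ for which
the resulting estimate is essentially lossless.\par

Two further ideas are borrowed. We separate the variables modulo $p$ by the broad-narrow dichotomy of Bourgain and Guth
\cite{BG2011}. Also, the pointwise comparison of square functions at different scales is a feature of the high-low method
of Guth, Maldague and Wang \cite{GMW2024}.\par

The weighted congruencing estimate is proved in \S2, and in \S3 we choose the scale and obtain Theorem
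\ref{theorem1.2}. In \S4 we give a condensed account of Wooley's shifting argument, for which we claim no novelty. This
settles Theorem \ref{theorem1.1} for $s\le u$. The remaining range is handled in \S5 by a rescaling that avoids any
estimation of singular series or singular integrals.\par

Statements involving $\varepsilon$ are asserted for every $\varepsilon>0$, and implicit constants depend at most on $k$,
$s$ and $\varepsilon$. We write $\mathbb T=\mathbb R/\mathbb Z$, and $\|\theta\|$ for the distance from $\theta$ to the
nearest integer. The symbol $\oint$ denotes integration over $(\mathbb T^d)^k$, and we usually suppress the variable of
integration.

\section{A weighted form of Linnik's lemma}
In this section and the next we fix $d\in \{1,2\}$, and abbreviate $R_d$ to $R$ and $J_d$ to $J$. When $x\in R$ and
$\balp=(\alpha_1,\ldots ,\alpha_k)\in (\mathbb T^d)^k$, put
\[
\psi(x;\balp)=\alpha_1\cdot x+\alpha_2\cdot x^2+\ldots +\alpha_k\cdot x^k,
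\]
where the powers are formed in $R$, and the dot is the scalar product in $d$ coordinates. Define
\begin{equation}\label{2.1}
F=F_d(\balp;X)=\sum_{x\in \mathcal B(X)}e(\psi(x;\balp)),
\end{equation}
so that $J(X)=\oint |F|^{2t}$ by orthogonality.\par

Let $p>k$ be a prime, and suppose that $X=p^N$. Denote by $\pi:R\to \mathbb F_p$ the ring homomorphism that reduces the
constant term modulo $p$. For $c\in \mathbb F_p$, let $G_c$ be the part of the sum \eqref{2.1} with $\pi(x)=c$. For
$n\ge 1$ and $\xi\in \mathcal B(p^n)$, let $F_{n,\xi}$ be the part with $x\equiv \xi\mmod{p^n}$. By the binomial
theorem, the system \eqref{1.2} is invariant under $x\mapsto \xi+p^nx$, and hence
\begin{equation}\label{2.2}
\oint |F_{n,\xi}|^{2t}=J(X/p^n)\quad (1\le n\le N).
\end{equation}
Our square functions are
\[
S_n=\sum_{\xi\in \mathcal B(p^n)}|F_{n,\xi}|^2\quad \text{and}\quad
S_{n,c}=\sum_{\substack{\xi\in \mathcal B(p^n)\\ \pi(\xi)=c}}|F_{n,\xi}|^2\quad (n\ge 1),
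\]
together with $S_{0,c}=|G_c|^2$. Thus, for every $n\ge 0$, one has
\begin{equation}\label{2.3}
S_{n,c}=\sum_{\substack{x,y\in \mathcal B(X)\\ \pi(x)=\pi(y)=c\\ x\equiv y\mmod{p^n}}}
e\bigl( \psi(x;\balp)-\psi(y;\balp)\bigr) .
\end{equation}
Each $S_n$ is a non-negative trigonometric polynomial with mean $X^d$. It is therefore positive almost everywhere, and we
may divide by it under the integral sign.\par

We begin with the familiar non-singularity property behind Linnik's lemma.

\begin{lemma}\label{lemma2.1}
Let $1\le r\le k$ and $b\ge 1$, and let $c_r,\ldots ,c_k$ be distinct non-zero elements of $\mathbb F_p$. Suppose that
$x_i,y_i\in R$ satisfy $\pi(x_i)=\pi(y_i)=c_i$ for $r\le i\le k$. Then the congruences
\begin{equation}\label{2.4}
\sum_{i=r}^k(x_i^j-y_i^j)\equiv 0\mmod{p^b}\quad (r\le j\le k)
\end{equation}
hold if and only if $x_i\equiv y_i\mmod{p^b}$ for $r\le i\le k$.
\end{lemma}

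\begin{proof} Write $x_i^j-y_i^j=m_{ij}(x_i-y_i)$, with $m_{ij}=x_i^{j-1}+x_i^{j-2}y_i+\ldots +y_i^{j-1}$. We regard
\eqref{2.4} as a square linear system in the differences $x_i-y_i$, with determinant $\Delta$. Since
$\pi(m_{ij})=jc_i^{j-1}$ and $p>k$, we have
\[
\pi(\Delta)=\prod_{j=r}^kj\cdot \prod_{i=r}^kc_i^{r-1}\cdot \prod_{r\le i<i'\le k}(c_{i'}-c_i)\ne 0.
\]
An element $z+h\tau$ with $p\nmid z$ is a unit modulo $p^b$, because $(z+h\tau)(z-h\tau)=z^2$. The matrix $(m_{ij})$ is
therefore invertible over $R/p^bR$, and the lemma follows.
\end{proof}

The next lemma is the key step.

\begin{lemma}\label{lemma2.2}
Let $n\ge 1$ and $\xi\in \mathcal B(p^n)$, and suppose that $c_1,\ldots ,c_k$ and $\pi(\xi)$ are distinct elements of
$\mathbb F_p$. Then
\[
\oint \frac{|G_{c_1}G_{c_2}\cdots G_{c_k}|^2}{S_nS_{2n}\cdots S_{kn}}\,|F_{n,\xi}|^{2t}\le \oint |F_{n,\xi}|^{2t}.
\]
\end{lemma}

\begin{proof} For $1\le r\le k+1$, put
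\[
T_r=\oint |F_{n,\xi}|^{2t}\prod_{i=r}^k\frac{S_{(r-1)n,c_i}}{S_{in}}.
\]
The lemma asserts that $T_1\le T_{k+1}$, so it suffices to show that $T_r\le T_{r+1}$ for $1\le r\le k$.\par

Given $\mathbf a=(a_r,\ldots ,a_k)$ with $a_j\in (\mathbb Z/p^{rn}\mathbb Z)^d$, define
\[
\chi_{\mathbf a}(x)=e\biggl( p^{-rn}\sum_{j=r}^ka_j\cdot (x-\xi)^j\biggr) \quad (x\in R).
\]
Multiplication by an element of $R$ is a linear map on $\mathbb Z^d$. By the binomial theorem, therefore, there is a
point $\btet_{\mathbf a}\in (\mathbb T^d)^k$ with
$\chi_{\mathbf a}(x)=\chi_{\mathbf a}(0)e(\psi(x;\btet_{\mathbf a}))$ for all $x$. Up to a unimodular constant, the
translation $\balp\mapsto \balp+\btet_{\mathbf a}$ thus multiplies the term indexed by $x$ in \eqref{2.1} by
$\chi_{\mathbf a}(x)$.\par

When $x\equiv \xi\mmod{p^n}$ we have $\chi_{\mathbf a}(x)=1$, so this translation leaves $|F_{n,\xi}|$ unchanged. Also,
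the function $\chi_{\mathbf a}$ is constant on each residue class modulo $p^{rn}$, so $S_{in}$ is unchanged for every
$i\ge r$. Consequently, the value of $T_r$ is not altered if we replace the product $\prod_{i=r}^kS_{(r-1)n,c_i}$ by the
average of its translates over all $\mathbf a$.\par

Expand this product by \eqref{2.3}, using variables $x_i,y_i$ in the factor indexed by $i$. By orthogonality, the average
over $\mathbf a$ retains precisely the terms with
\[
\sum_{i=r}^k\bigl( (x_i-\xi)^j-(y_i-\xi)^j\bigr) \equiv 0\mmod{p^{rn}}\quad (r\le j\le k).
\]
The elements $c_i-\pi(\xi)$ are distinct and non-zero, so by Lemma \ref{lemma2.1} these are the terms with
$x_i\equiv y_i\mmod{p^{rn}}$ for $r\le i\le k$. The average is therefore $\prod_{i=r}^kS_{rn,c_i}$, and
\[
T_r=\oint |F_{n,\xi}|^{2t}\prod_{i=r}^k\frac{S_{rn,c_i}}{S_{in}}.
\]
The factor with $i=r$ is $S_{rn,c_r}/S_{rn}\le 1$. On discarding it, we obtain $T_r\le T_{r+1}$.
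\end{proof}

We now sum over $\xi$. Let $H=H(\balp)$ be the $(k+1)$-th largest of the $p$ numbers $|G_c|^2$, counted with multiplicity,
and put
\begin{equation}\label{2.5}
W_n=\frac{H^k}{S_nS_{2n}\cdots S_{kn}}.
\end{equation}

\begin{lemma}\label{lemma2.3}
When $1\le n\le N$, one has
\[
\oint S_n^t\max\{1,W_n\}\le 2p^{k+dtn}J(X/p^n).
\]
\end{lemma}

\begin{proof} Fix $\xi\in \mathcal B(p^n)$. At each point $\balp$, there are at least $k$ elements $c\ne \pi(\xi)$ with
$|G_c|^2\ge H$. Hence $H^k\le \sum_{\mathbf c}|G_{c_1}\cdots G_{c_k}|^2$, where the sum is over the at most $p^k$ tuples
permitted in Lemma \ref{lemma2.2}. That lemma and \eqref{2.2} give
\[
\oint (1+W_n)|F_{n,\xi}|^{2t}\le (1+p^k)J(X/p^n).
\]
By H\"older's inequality, one has $S_n^t\le p^{dn(t-1)}\sum_\xi |F_{n,\xi}|^{2t}$. The conclusion follows on summing over
the $p^{dn}$ values of $\xi$.
\end{proof}

\section{Choosing a scale}
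We next show that $H^t$ is bounded pointwise, with little loss, by one of the integrands in Lemma \ref{lemma2.3}. It is
here that the relation $t=1+2+\ldots +k$ is used.

\begin{lemma}\label{lemma3.1}
Let $l$ and $m$ be natural numbers, and put $\delta=2/m$. Then for almost every $\balp$, there is an integer $n$ with
$l\le n\le k^ml$ for which
\begin{equation}\label{3.1}
H^t\le p^{\delta tn}S_n^t\max\{1,W_n\}.
\end{equation}
\end{lemma}

\begin{proof} We may suppose that $H$ and all of the $S_n$ are positive at $\balp$. Define $\phi(n)$ by means of the
relation $H=p^{n\phi(n)}S_n$. Cauchy's inequality gives $|G_c|^2\le p^{dn}S_n$ for every $c$, so that $\phi(n)\le 2$. On
taking logarithms and recalling \eqref{2.5}, we see that \eqref{3.1} fails precisely when
\[
\phi(n)>\delta+\max\biggl\{ 0,\ \frac{\phi(n)+2\phi(2n)+\ldots +k\phi(kn)}{t}\biggr\} .
\]
The fraction here is a weighted mean of the numbers $\phi(jn)$. Failure at $n$ therefore implies both that $\phi(n)>0$,
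and that $\phi(jn)<\phi(n)-\delta$ for some $j$ with $1\le j\le k$.\par

Suppose that \eqref{3.1} fails throughout the stated range. Starting from $l$, and passing $m$ times from $n$ to such a
multiple $jn$, we reach an integer $n$ in this range with $\phi(n)<2-m\delta=0$. This is a contradiction.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.2}] Let $l$, $m$ and $\delta$ be as in Lemma \ref{lemma3.1}, and suppose
that $X=p^N$ with $N>k^ml$. By separating the $k$ largest terms in the sum $F=\sum_cG_c$, we obtain
$|F|\le k\max_c|G_c|+pH^{1/2}$. Hence
\begin{equation}\label{3.2}
J(X)\le (2k)^{2t}\sum_{c\in \mathbb F_p}\oint |G_c|^{2t}+(2p)^{2t}\oint H^t.
\end{equation}

\par The sum over $c$ counts the solutions of \eqref{1.2} in which all $2t$ variables have the same image under $\pi$.
There are $p$ choices for this image, and then $p^{d-1}$ choices for the class modulo $p$ of each of the first $2t-1$
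variables. The class of the last variable is determined by the linear equation in \eqref{1.2}. Once the classes are
fixed, H\"older's inequality and \eqref{2.2} show that there are at most $J(X/p)$ solutions. Since
$1+(d-1)(2t-1)\le dt$ for $d\in \{1,2\}$, the sum over $c$ is at most $p^{dt}J(X/p)$.\par

We bound $H^t$ by the sum of the right hand side of \eqref{3.1} over $l\le n\le k^ml$, and apply Lemma \ref{lemma2.3}.
Then \eqref{3.2} yields
\begin{equation}\label{3.3}
J(p^N)\le (2k)^{2t}p^{dt}J(p^{N-1})+2p^k(2p)^{2t}\sum_{n=l}^{k^ml}p^{(d+\delta)tn}J(p^{N-n}).
\end{equation}

\par Given $\varepsilon>0$, choose $m$ so large that $(t+1)\delta\le \varepsilon$. Next choose the prime $p>k$, and after
that the integer $l$, so large that
\begin{equation}\label{3.4}
(2k)^{2t}p^{-\varepsilon}\le \tfrac{1}{2}\quad \text{and}\quad 2p^k(2p)^{2t}\sum_{n\ge l}p^{-\delta n}\le \tfrac{1}{2}.
\end{equation}
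Finally, take $C=C(k,\varepsilon)$ so that the bound $J(p^N)\le Cp^{(dt+\varepsilon)N}$ holds for $0\le N\le k^ml$. This
bound then holds for all $N$ by induction. Indeed, by \eqref{3.4} and the inductive hypothesis, each of the two terms on
the right hand side of \eqref{3.3} is at most $\tfrac{1}{2}Cp^{(dt+\varepsilon)N}$. Since $J(X)$ is non-decreasing in
$X$, and $p$ depends only on $k$ and $\varepsilon$, we conclude that $J(X)\ll X^{dt+\varepsilon}$ for all
$X\in \mathbb N$.
\end{proof}

\section{Shifting to the complete systems}
The argument of this section is that of \cite[\S\S2 and 3]{Woo2026a}, which builds on \cite{Woo2015a} and \cite{BW2017}.
We have merged its two applications of H\"older's inequality into one.

\begin{lemma}\label{lemma4.1}
When $0<s\le u$, one has $I_{s,k}(X)\ll X^{s+\varepsilon}$.
\end{lemma}

\begin{proof} Since $I_{s,k}(X)\le I_{u,k}(X)^{s/u}$, we may suppose that $s=u$. Put $Y=tX$. In $R_2$ one has
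$(z+h\tau)^j=z^j+jhz^{j-1}\tau$, so that the sum \eqref{2.1} with $d=2$ may be written as
\[
F_2(\balp,\bbet;Y)=\sum_{0\le z,h<Y}e\biggl( \sum_{j=1}^k(\alpha_jz^j+j\beta_jhz^{j-1})\biggr) \quad
(\balp,\bbet\in \mathbb T^k).
\]
By orthogonality, the mean value
\[
M=\int_{\mathbb T^k}\int_{\mathbb T^k}|F_1(\bbet;Y)|^{2u}|F_2(\balp,\bbet;Y)|^2\d\balp \d\bbet
\]
is the number of solutions of the system
\begin{equation}\label{4.1}
\sum_{i=1}^u(v_i^j-w_i^j)=j(h_1-h_2)z^{j-1}\quad (1\le j\le k),
\end{equation}
in integers $v_i,w_i,h_1,h_2,z$ lying in $[0,Y)$. Here, the integration over $\balp$ has forced the two copies of $z$ to
be equal.\par

Meanwhile, the mean value $I_{u,k}(X)$ counts the tuples of integers $x_i,y_i\in [1,X]$ with
$\sum_{i=1}^u(x_i^j-y_i^j)=0$ for $2\le j\le k$. Given such a tuple, put $h=\sum_{i=1}^u(x_i-y_i)$. For each integer $z$
with $0\le z<X$, the binomial theorem gives
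\[
\sum_{i=1}^u\bigl( (x_i+z)^j-(y_i+z)^j\bigr) =jhz^{j-1}\quad (1\le j\le k).
\]
Moreover, as $|h|\le uX$, there are $Y-|h|\ge X$ representations $h=h_1-h_2$ with $0\le h_1,h_2<Y$. Each tuple thus
produces at least $X^2$ solutions of \eqref{4.1}, and can be recovered from any one of them. By H\"older's inequality and
Theorem \ref{theorem1.2}, we conclude that
\[
X^2I_{u,k}(X)\le M\le J_1(Y)^{u/t}J_2(Y)^{1/t}\ll X^{u+2+\varepsilon}.\qedhere
\]
\end{proof}

\section{Sharp estimates above the critical exponent}
It remains to obtain a bound free of $\varepsilon$ when $s>u$. For $X\in \mathbb N$ and $L\ge 2$, define
\[
\mathcal E(X,L)=\{ \bbet\in \mathbb T^{k-1}:|f_k(\bbet;X)|\ge X/L\} .
\]
We use Weyl's estimate in the following standard form.

\begin{lemma}\label{lemma5.1}
There is a number $A=A(k)\ge 1$ such that, whenever $\bbet\in \mathcal E(X,L)$, there is a natural number $q\le L^A$ with
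$\|q\beta_j\|\le L^AX^{-j}$ for $2\le j\le k$.
\end{lemma}

\begin{proof} This is \cite[Proposition 4.3]{GT2012}, a consequence of Weyl differencing, applied with $\delta=1/(8L)$.
The conclusion there concerns the coefficients with respect to the basis $\binom{x}{j}$, and one passes to the monomial
basis on multiplying $q$ by $k!$. Since $L\ge 2$, all constants may be absorbed into $L^A$.
\end{proof}

On the arcs supplied by this lemma, the normalised exponential sum hardly depends on its length. We may therefore replace
$X$ by a power of $L$ before applying Lemma \ref{lemma4.1}.

\begin{lemma}\label{lemma5.2}
One has ${\rm mes}\,\mathcal E(X,L)\ll L^{2u+\varepsilon}X^{-u}$.
\end{lemma}

\begin{proof} Write $\mu(X,L)=X^u\,{\rm mes}\,\mathcal E(X,L)$. Lemma \ref{lemma4.1} shows that
\begin{equation}\label{5.1}
\mu(X,L)\le X^u(L/X)^{2u}I_{u,k}(X)\ll L^{2u}X^\varepsilon .
\end{equation}
Put $Q=L^A$ and $Y=\lceil KQ^3\rceil$, where $K$ is sufficiently large in terms of $k$. When $X\le Y$, the lemma follows
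from \eqref{5.1}. When $X>Y$, we shall show that $\mu(X,L)\le \mu(Y,2L)$, and the lemma then follows by applying
\eqref{5.1} to $\mu(Y,2L)$.\par

Consider pairs $(\mathbf r,\btet)$, in which $\mathbf r=(r_2,\ldots ,r_k)\in \mathbb T^{k-1}$ is a rational point with
least common denominator $q\le Q$, and $\btet\in [-Q,Q]^{k-1}$. For $Z\in \{X,Y\}$, put
\[
\bbet_Z(\mathbf r,\btet)=(r_j+\theta_jZ^{-j})_{2\le j\le k}\in \mathbb T^{k-1}.
\]
Distinct points $\mathbf r$ differ by at least $Q^{-2}$ in some coordinate, and $2QZ^{-2}<Q^{-2}$, so the map $\bbet_Z$
is injective. For each fixed $\mathbf r$ it multiplies measure by $Z^{-u}$, since $2+\ldots +k=u$.\par

Now split the exponential sum into residue classes modulo $q$. Each class gives a Riemann sum of mesh $q/Z$ for a
unimodular function with derivative $O(Q)$. We thus obtain the usual major arc approximation
\begin{equation}\label{5.2}
\frac{f_k(\bbet_Z(\mathbf r,\btet);Z)}{Z}=\frac{1}{q}\sum_{b=1}^qe\biggl( \sum_{j=2}^kr_jb^j\biggr)
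\int_0^1e\biggl( \sum_{j=2}^k\theta_j\gamma^j\biggr) \d\gamma +O(Q^2/Z).
\end{equation}
The main term is independent of $Z$, and by our choice of $K$ the error is at most $1/(4L)$.\par

By Lemma \ref{lemma5.1}, every point of $\mathcal E(X,L)$ has the form $\bbet_X(\mathbf r,\btet)$. By \eqref{5.2}, the
corresponding point $\bbet_Y(\mathbf r,\btet)$ lies in $\mathcal E(Y,2L)$. This correspondence is injective and
multiplies measure by $(X/Y)^u$, whence $\mu(X,L)\le \mu(Y,2L)$, as required.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}] When $s\le u$, the bound \eqref{1.1} follows from Lemma
\ref{lemma4.1}. When $s>u$, we dissect dyadically according to the size of $|f_k(\bbet;X)|$, which is at most $X$. Lemma
\ref{lemma5.2}, with $\varepsilon=s-u$, then gives
\[
I_{s,k}(X)\le \sum_{i\ge 1}(2^{1-i}X)^{2s}\,{\rm mes}\,\mathcal E(X,2^i)\ll X^{2s-u}\sum_{i\ge 1}2^{-i(s-u)}
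\ll X^{2s-u}.
\]
Since $u=(k^2+k-2)/2$, this establishes \eqref{1.1} in all cases.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDG2016}
J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees
higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BG2011}
J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct.
Anal. \textbf{21} (2011), 1239--1295.

\bibitem{BW2017}
J. Brandes and T. D. Wooley, \emph{Vinogradov systems with a slice off}, Mathematika \textbf{63} (2017), 797--817.

\bibitem{GT2012}
B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2)
\textbf{175} (2012), 465--540.

\bibitem{GLYZ2021}
S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve},
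Amer. J. Math. \textbf{143} (2021), 1983--1998.

\bibitem{GZK2020}
S. Guo and P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov-Chubarikov-Karatsuba systems},
Adv. Math. \textbf{360} (2020), article no. 106889, 56pp.

\bibitem{GMW2024}
L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024),
875--917.

\bibitem{HB2022}
D. R. Heath-Brown, \emph{The cubic case of Vinogradov's mean value theorem}, Essent. Number Theory \textbf{1} (2022),
1--12.

\bibitem{Lin1943}
Yu. V. Linnik, \emph{On Weyl's sums}, Mat. Sbornik N.S. \textbf{12} (1943), 28--39.

\bibitem{Woo2012}
T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. (2) \textbf{175} (2012),
1575--1627.

\bibitem{Woo2015a}
T. D. Wooley, \emph{Rational solutions of pairs of diagonal equations, one cubic and one quadratic}, Proc. London Math.
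Soc. (3) \textbf{110} (2015), 325--356.

\bibitem{Woo2015b}
T. D. Wooley, \emph{Multigrade efficient congruencing and Vinogradov's mean value theorem}, Proc. London Math. Soc. (3)
\textbf{111} (2015), 519--560.

\bibitem{Woo2016}
T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294}
(2016), 532--561.

\bibitem{Woo2019}
T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math.
Soc. (3) \textbf{118} (2019), 942--1016.

\bibitem{Woo2026a}
T. D. Wooley, \emph{The main conjecture for a Vinogradov subsystem}, preprint, 2026, arXiv:2610.05515.

\bibitem{Woo2026b}
T. D. Wooley, \emph{Efficient congruencing in $\mathbb Z[t]$ modulo $t^2$}, preprint, 2026, arXiv:2611.03487.

\end{thebibliography}

\end{document}
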